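\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}

\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem*{conjecture}{Conjecture}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{maincor}{Corollary to Main Theorem}
\newtheorem*{linkthm}{Linking Theorem}
\newtheorem*{absthm}{Absorber Theorem}
\newtheorem*{clearthm}{Clearing Theorem}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem*{note}{Note}

\newcommand{\K}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cA}{\mathcal{A}}

\title{Universal cycles on the $k$-subsets of $[n]$\\ when $n$ is close to $k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that if $k$ is large and $n\ge k+(\log k)^C$, where $C$ is an absolute constant, then there is a universal cycle on the $k$-subsets of $[n]$ if and only if $k$ divides $\binom{n-1}{k-1}$. In particular, the threshold in the conjecture of Chung, Diaconis, and Graham satisfies $n_0(k)=(1+o(1))k$.
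\end{abstract}

\section{Introduction}

Write the string $0123413024$ around a circle. Its ten pairs of neighboring symbols are the ten $2$-subsets of $\{0,1,2,3,4\}$. More generally, a \emph{universal cycle} on the $k$-subsets of $[n]=\{0,1,\dots,n-1\}$ is a cyclic string of length $\binom nk$ in which every $k$-subset of $[n]$ occurs, in some order, as $k$ consecutive symbols.

Chung, Diaconis, and Graham \cite{CDG} studied these cycles in 1992. Each occurrence of a symbol belongs to $k$ blocks, so a universal cycle can exist only if $k$ divides $\binom{n-1}{k-1}$. They proposed the following converse.

\begin{conjecture}[Chung, Diaconis, and Graham]
For each $k$ there is a threshold $n_0(k)$ such that the divisibility condition is sufficient for all $n\ge n_0(k)$.
\end{conjecture}

We write $n_0(k)$ for the least such threshold greater than $k$. In 1993, Jackson \cite{Ja} settled $k=3$, and $k=4$ for odd $n$. In 1994, Hurlbert \cite{Hu} treated $k\in\{3,4,6\}$ for large $n$ coprime to $k$. In 2013, Rudoy \cite{Ru} used sums and products of cycles to reduce the remaining case $k=4$, $n\equiv2\pmod 8$, $n\ge18$, to the two values $n=18$ and $n=26$. Approximate versions appear in \cite{CHHM,DL}, and the conjecture itself was proved in \cite{GJKO}.

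\begin{theo}[Glock, Joos, K\"uhn, and Osthus]\label{gjko}
The threshold $n_0(k)$ is finite for every $k$.
\end{theo}

Their proof uses a decomposition theorem for hypergraphs of fixed uniformity, and they state no bound on $n_0(k)$. The recent decompositions of complete hypergraphs into tight Hamilton cycles (see \cite{Ba}) also concern fixed uniformity. In the other direction, Stevens et al.\ \cite{St} showed that there is no universal cycle when $n=k+2$ and $k\ge2$, so $n_0(k)\ge k+3$ for odd $k\ge3$. Curtis, Hines, Hurlbert, and Moyer \cite{CHHM}, citing computations of Jackson, suggested that $n\ge k+3$ may always be enough. We come within a polylogarithmic additive term of this.

\begin{mainthm}
There are absolute constants $C$ and $k_0$ with the following property. If $k\ge k_0$ and $n\ge k+(\log k)^C$, then a universal cycle on the $k$-subsets of $[n]$ exists if and only if $k$ divides $\binom{n-1}{k-1}$.
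\end{mainthm}

\begin{maincor}
We have $n_0(k)=(1+o(1))k$. For all sufficiently large $n$, the divisibility condition is sufficient simultaneously for every $k$ with $2\le k\le n-(\log n)^C$. In particular, there is a universal cycle on the $k$-subsets of $[2k+1]$ for all large $k$.
\end{maincor}

The proof colors $[n]$ with three colors and sorts the $k$-sets into types by their color counts. We set aside a few extreme types and build an absorber that can take in any subfamily of them satisfying the divisibility condition. The other types are then covered completely, one at a time, by random walks that borrow a few sets from types not yet treated. Whatever remains goes into the absorber.

Several of the general ideas have earlier sources. Gluing strings along $k-1$ common symbols is the cycle addition of \cite{Ru}, and is also used in \cite{GJKO}. Random tight walks appear in \cite{GJKO,JK}, and absorbers for tight cycles in \cite{LPS}. Covering in small random portions is R\"odl's method \cite{Ro}, and pushing a leftover into a reserved family is the cover-down step of iterative absorption \cite{GKLO}. Freezing constraints that are nearly violated goes back to Beck \cite{Be}. Our absorber is an omni-absorber in the sense of Delcourt and Postle \cite{DP}, and its bounded-degree routing graph is in the spirit of Montgomery's templates \cite{Mo}. The proof of the Main Theorem uses no existence theorem for designs.

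\section{Definitions}

\subsection{General}
Put $m=n-k$ and $L=\lceil\log k\rceil$, with natural logarithms. Fix an absolute constant $C_1\ge100$, large enough for Lemma \ref{thinning}. We assume throughout that $k$ is large and $m\ge L^{10C_1}$. Asymptotic notation refers to $k\to\infty$, uniformly in $m$. An event holds \textbf{with high probability} if it fails with probability $e^{-\Omega(m)}$. Let
\begin{gather*}
\varepsilon=L^{-2},\qquad \beta=L^{-3/2},\qquad \delta=L^{-30},\qquad \ell=\lceil 20L/\log L\rceil,\\
H=L^2,\qquad q=L^{-C_1}m,\qquad J=L^{C_1+4},\qquad M=k^7,
\end{gather*}
and choose $T\equiv1\pmod k$ with $L^L\le T\le2L^L$. Note that $q\ge m^{0.9}$ and $e^{O(L)}=T^{o(1)}$.

Let $\K$ be the family of $k$-subsets of $[n]$, so $|\K|\le(en/m)^m\le e^{3mL}$. The \textbf{holes} of $X\in\K$ are the $m$ symbols outside $X$. We write $S+x$ and $S-x$ for adding and deleting a symbol. The \textbf{distance} between $X,Y\in\K$ is $|X\setminus Y|$, and balls refer to this distance. A family is \textbf{thin} if every ball of radius $3L$ contains at most $H$ of its members.

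\subsection{Trails}
A \textbf{window} of a string is the set formed by $k$ consecutive symbols. A \textbf{trail} is a string whose windows all have $k$ elements and are all different. It \textbf{covers} these windows. Its \textbf{ends} are the strings formed by its first and last $k-1$ symbols, and we regard it as an arc from the first end to the last. A \textbf{system} is a collection of trails, no two of which share a window. It is \textbf{Eulerian} if its digraph is connected and has equal indegree and outdegree at every vertex.

\begin{lem}\label{euler}
The sets covered by an Eulerian system are the windows of one cyclic string, each occurring once. In particular, the number of them containing any given symbol is divisible by $k$.
\end{lem}
\begin{proof}
Follow an Euler tour of the digraph, overlapping consecutive trails in their common end. Each position of the resulting cyclic string lies in $k$ windows.
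\end{proof}

A \textbf{walk} is a string in which symbols at most $k$ positions apart are different. Two windows of a walk that are at most $k$ steps apart are different, because the later one contains the symbol that immediately follows the earlier one.

\subsection{Types}
Split $[n]$ into three color classes whose sizes differ by at most one. The \textbf{type} of a $k$-set is the vector $\tau=(k_1,k_2,k_3)$ of its color counts. We write $m_c$ for its number of holes of color $c$, and $\K_\tau$ for the family of sets of type $\tau$. Let $\rho(\tau)$ be the least of the six numbers $k_c/k$ and $m_c/m$. The type is \textbf{rich} if $\rho(\tau)\ge\varepsilon$.

A \textbf{move} with source $a$ and target $b\ne a$ changes $\tau$ to $\tau+e_b-e_a$. The types form part of a triangular lattice, and $d(\tau,\sigma)$ denotes the least number of moves between two of them. Along a shortest path every count changes monotonically. We have
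\begin{equation}\label{ratio}
\frac{|\K_{\tau+e_b-e_a}|}{|\K_\tau|}=\frac{k_a}{k_b+1}\cdot\frac{m_b}{m_a+1}.
\end{equation}
So the sizes of adjacent rich types differ by a factor of at most $\varepsilon^{-2}$, and along a path of $O(\ell)$ rich types the size changes by a factor of $T^{o(1)}$.

A \textbf{$j$-cell} is a nonempty family consisting of all sets of one type that contain a given $(k-j)$-set. There are at most $e^{5mL}$ cells with $j\le L$. In a rich type, a $1$-cell has between $\varepsilon m$ and $m+1$ members, and an $L$-cell has at least $(\varepsilon m/L)^L\ge m^{0.9L}$.

During the construction, sets become \textbf{used}. A rich type is \textbf{light} if at most a fraction $\beta$ of each of its $1$-cells is used. It is \textbf{clean} if, in addition, at most a fraction $k^{-10}$ of each of its $L$-cells is used.

A \textbf{free step} appends to a walk a uniformly random symbol of a prescribed color, subject to the result being a walk. A \textbf{cautious step} also requires the new window to be unused. Both can be taken backwards as well. In light types, $O(L)$ cautious steps give any outcome at most $1+o(1)$ times its probability under free steps.

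\begin{rem}
The number of choices at a free step depends only on the colors. Hence free steps from a uniformly random string with prescribed colors produce a uniformly random walk with prescribed colors. Such a walk can equally be generated backwards, and each of its windows is uniform in its type.
\end{rem}

\section{Random Placement}

All our trails will be chosen by the procedure of this section.

\subsection{Construction}
A \textbf{round} consists of a fixed number of trials. Each trial has a random \textbf{proposal}, which is a list of $k$-sets, usually the windows of some strings. Its distribution may depend on the past. We draw the proposal conditioned on being acceptable, and mark its sets as used.

Each round comes with a \textbf{load bound} $\lambda:\K\to[0,\infty]$, fixed at its start, such that for every $Y$ and every history
\[
\sum_{\text{trials}}\Pr(\text{the proposal is acceptable and contains }Y\mid\text{the past})\le\lambda(Y).
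\]
We write $\lambda(\cC)=\sum_{Y\in\cC}\lambda(Y)$. The \textbf{quota} of a $1$-cell $\cC$ is $q(\cC)=16\lambda(\cC)+q$. A $(k-1)$-set is \textbf{saturated} once one of its at most three $1$-cells has received at least its quota of sets in this round. A $k$-set is \textbf{blocked} if it contains a saturated set. A proposal is \textbf{acceptable} if its sets are distinct, unused, and unblocked, and form a thin family. Thus a $1$-cell receives at most $q(\cC)+H$ sets.

The state of the round is \textbf{regular} if
\begin{enumerate}
\item[(R1)] for every ball of radius $2L$, at most $J$ saturated sets are contained in members of the ball, and
\item[(R2)] every $L$-cell $\cC$ has received at most $8\lambda(\cC)+m^2$ sets.
\end{enumerate}
We abandon the round if its state becomes irregular.

A round is \textbf{negligible} in a rich type if, in its regular states, it has used at most $L^3q$ sets of each $1$-cell and at most a fraction $T^{-1/5}$ of each $L$-cell. This holds whenever $\lambda\le T^{-1/2}$ on the type.

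\begin{note}
When a statement assumes that a type is light or clean, we mean that it is so in every regular state of the rounds concerned. We verify these assumptions by adding up the allowances of all rounds.
\end{note}

\subsection{Properties}
Let $Z_1,Z_2,\ldots\in[0,b]$ be finitely many random variables revealed in turn. Let $Z$ be their sum and $E$ the sum of their conditional expectations given the past. Then
\begin{equation}\label{chernoff}
\Pr(Z\ge t,\ E\le t/4)\le e^{-t/(2b)},\qquad \Pr(Z\le t,\ E\ge4t)\le e^{-t/b}.
\end{equation}
Indeed, $e^z\le1+2z$ and $e^{-z}\le1-z/2$ on $[0,1]$, so $e^{(Z-2E)/b}$ and $e^{(E/2-Z)/b}$ have expectation at most $1$.

\begin{lem}\label{round}
Suppose that in every regular state the proposal is acceptable with probability at least $1/2$. Then with high probability the round is completed and all its states are regular.
\end{lem}
\begin{proof}
After conditioning, the probabilities of using $Y$ add up to at most $2\lambda(Y)$. A trial puts at most $H$ sets in an $L$-cell. By \eqref{chernoff}, (R2) therefore fails with probability at most $e^{5mL}e^{-m^2/(2H)}$.

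For (R1), fix $J$ different $1$-cells inside a ball of radius $2L+1$. Any two share at most one set. Give a set weight $q/q(\cC)$ if $\cC$ is the only one of these cells containing it, and weight $0$ otherwise. A trial uses weight at most $H$, and the conditional expectations add up to at most $Jq/8$. If all $J$ cells reach their quotas, the weight used is at least $\sum_\cC(q(\cC)-J)q/q(\cC)\ge Jq/2$. This has probability at most $e^{-Jq/(4H)}$. There are at most $e^{3mL}n^{5LJ}$ choices of the ball and the cells. Since $L\log n=o(q/H)$ and $Jq/H=L^2m$, a union bound finishes the proof.
\end{proof}

The next two lemmas are our tools for showing that proposals are acceptable.

\begin{lem}\label{spread}
Grow a walk from a fixed string of length between $k-3$ and $k+L$, in one direction or independently in both, for at most $2T$ steps. Suppose that at each step no symbol has conditional probability above $1/q$.
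\begin{enumerate}
\item[(a)] A window at least $L$ steps out is within distance $L/2$ of a given $k$-set with probability at most $m^{-L/3}$, even conditioned on everything before its last $L$ steps.
\item[(b)] With probability $1-o(1)$, any two windows at least $50L$ steps apart have distance greater than $10L$. In that case the walk is a trail, and if we choose $O(1)$ sets within distance $L/4$ of each window, every ball of radius $3L$ contains $O(L)$ of them.
\item[(c)] In a regular state, the following holds with probability $1-o(1)$. No new window contains a saturated set, except possibly the set of an end of the starting string, and no set within distance $L/4$ of a window at least $L$ steps out is blocked.
\end{enumerate}
\end{lem}
\begin{proof}
Let $L\le s\le20L$, and condition on everything before the last $s$ steps leading to a window $W$. This fixes a subset $Q$ of $W$ of size $k-s$. If $|W\setminus Y|\le s/2$, then $|Y\setminus Q|\le3s/2$, and at least $s/2$ of the new symbols lie in $Y\setminus Q$. The probability of this is at most $2^s(30L/q)^{s/2}\le m^{-L/3}$. Taking $s=L$ gives (a).

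Of two windows at least $50L$ steps apart, one has $20L$ outermost symbols that can be revealed after the other window is known. Taking $s=20L$ and summing over $O(T^2)$ pairs gives the first claim of (b), and the other claims follow from it.

For (c), a saturated set that lies in a new window but not in the preceding end contains the new symbol and determines it. By (R1), this happens in the first $L$ steps with probability $O(LJ/q)$. Now let $W$ be at least $L$ steps out, and condition on everything before its last $L$ steps. By (R1), at most $J$ saturated sets can lie in a set within distance $L/4$ of $W$. For each of them, apply (a) to a fixed $k$-set containing it. The total probability is $O(TJm^{-L/3})=o(1)$.
\end{proof}

\begin{lem}\label{hit}
Let $Y$ be a random set of a fixed rich type, and let $j\le L$. Suppose that, once $k-j$ of its symbols are known, the others are chosen in turn with prescribed colors, and that a symbol of color $c$ always has conditional probability at most $1/(m_c-O(L))$. Then $\Pr(Y\in\cU)$ is at most twice the largest density of the family $\cU$ in a $j$-cell of that type.
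\end{lem}
\begin{proof}
Suppose $j_c$ of the last $j$ symbols have color $c$. The cell has $\prod_c\binom{m_c+j_c}{j_c}$ members, each with probability at most $\prod_c j_c!/(m_c-O(L))^{j_c}$. The product of these two numbers is $1+o(1)$.
\end{proof}

In particular, a free step into a light type gives a used window with probability at most $2\beta$. After $L$ free steps, a window of a clean type is used with probability at most $2k^{-10}$. The same bounds hold if $O(1)$ of the older symbols of the window are replaced by symbols known earlier.

\section{Links}

We will produce many separate trails, and this section shows how to join them.

\subsection{Construction}
A \textbf{terminal} is a string of $k-1$ distinct symbols, together with a direction and an \textbf{itinerary}. The itinerary is an infinite sequence of colors for free steps in that direction, which has period $k$ after at most $k^3$ steps. A forward terminal and a backward terminal are \textbf{compatible} if their itineraries end in the same periodic pattern, read from left to right. A \textbf{link} between them is a trail from the first to the second.

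We also allow terminals with a marked pair of adjacent symbols $xy$. From such a terminal, the other $k-3$ symbols are continued by free steps on $[n]\setminus\{x,y\}$, and $xy$ is inserted again after every $k-1$ symbols. The first insertion will always be at least $k/3$ steps away. The result is again a walk, and each of its windows is within distance $2$ of a window of the underlying walk. Compatible marked terminals must have the same pair, and a link between them must have this periodic form.

The \textbf{shadow} of a terminal on $Y\in\K$ is the expected number of times $Y$ occurs as a window during the first $M$ steps from the terminal.

\begin{rem}
Recoloring one position of a periodic sequence changes the type of its windows by one move. So an itinerary can follow any path of $O(k)$ rich types, making one move per period. Two such changes interchange the colors $a$ and $b$ of two positions. In between, the type is shifted by $e_a-e_b$ or by $e_b-e_a$, whichever we prefer.
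\end{rem}

Suppose that the proposals of $O(\log L)$ rounds carry terminals. We call these terminals \textbf{scattered} if the following hold.
\begin{enumerate}
\item[(S1)] Each terminal is assigned to a set of its proposal that contains it, and the load bound is at most $1/k$ on the type of that set. Each set has $O(1)$ terminals, and each proposal has $O(k)$.
\item[(S2)] For every $Y$, the conditional expectations of the shadows cast on $Y$ by the successive trials add up to at most $T^{-1/3}$.
\end{enumerate}

\subsection{Properties}
\begin{lem}\label{mix}
Fix a color sequence of period $k$ whose windows have a rich type, and possibly delete two symbols from $[n]$. After at least $k^6$ free steps from any start, the string of the last $k$ symbols is within total variation distance $o(1)$ of a uniformly random string of distinct symbols with its colors.
\end{lem}
\begin{proof}
The colors evolve independently, so consider one of them. Its $\kappa\le k$ symbols in the current window form a queue, and its holes form a pool. At each step of this color, a random member of the pool joins the queue, and then the oldest member of the queue joins the pool. Give each symbol a position in $\mathbb Z_{\kappa+1}$, namely $0$ in the pool and $1,\dots,\kappa$ along the queue.

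Couple this process with a copy started from the uniform distribution, matching the choices by a bijection between the pools that fixes their common members. A symbol with the same position in both copies keeps this property, and at most $2\kappa$ symbols lack it at the start.

Follow one of these symbols until its positions agree. It visits the two pools alternately. The difference of its positions, taken in $\{1,\dots,\kappa\}$, goes down by one whenever it waits in the first pool and up by one whenever it waits in the second. The positions agree as soon as the difference leaves this interval. The waiting times are independent geometric variables with the same distribution, and until the positions agree, each visit and the gap after it take $O(k)$ steps.

The difference of two waiting times is symmetric, and is nonzero with probability at least $1/2$. The Erd\H os--Littlewood--Offord inequality \cite{Er} says that a sum of $s$ nonzero integers with independent uniform signs takes any given value with probability $O(s^{-1/2})$. Hence a sum of $k^3$ such differences lies in a given interval of length $k$ with probability $O(k^{-1/2})$. So from any state, the positions agree within $O(k^4)$ steps with probability at least $1/2$. Our color receives $\Omega(\varepsilon k^6)$ steps, so the copies fail to coincide with probability at most $2k2^{-k}$.
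\end{proof}

\subsection{The Linking Theorem}
\begin{linkthm}
Take a scattered family of terminals together with $O(1)$ further terminals, and suppose that all types on which they cast shadows are clean. With high probability the following holds. For any collection of disjoint compatible pairs of these terminals, one further round supplies links for all the pairs. It uses only those types, and is negligible in each.
\end{linkthm}
\begin{proof}
Let $\lambda$ be the total shadow. We first bound $\lambda$ on cells. A trial adds $O(kM)$ to the shadow on an $L$-cell $\cC$, and $|\cC|\ge m^{0.9L}$. By (S2) and \eqref{chernoff}, with high probability $\lambda(\cC)\le5T^{-1/3}|\cC|$ for all $L$-cells.

Now fix a $1$-cell, with $(k-1)$-set $S$. By (S1) and the quotas, $O(q\log L)$ terminals have $S$ as their set. By Lemma \ref{spread}(a), each casts a shadow $O(L)$ on the cell. From any other terminal, one of the first $L$ windows can contain $S$ only if a specified symbol is chosen at some step. These windows thus contribute $O(L^2/(\varepsilon m))$, and they contribute nothing unless the set to which the terminal is assigned lies within distance $2L$ of the cell. Later windows contribute $O(Mm^{-L/3})$. By thinness, such terminals add $O(L^6/m)$ per trial. Apply \eqref{chernoff} with $t=q$, noting that $mL=o(qm/L^6)$. With high probability, $\lambda(\cC)\le L^2q$ for all $1$-cells.

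We make one trial per pair. Its walk consists of three segments $P_1,P_2,P_3$, with consecutive segments overlapping in $k$ symbols. Each segment has $O(k^6)$ steps, at least $k^6$ of them in the periodic pattern, and $P_2$ is entirely periodic. We choose the lengths so that the colors agree and, for marked terminals, so do the insertions. This is possible since $k$ and $k-1$ are coprime.

Draw $P_2$ uniformly. By Lemma \ref{mix}, we can draw a free walk $P_1$ from the first terminal, depending only on the first $k$ symbols of $P_2$, that ends in those symbols with probability $1-o(1)$. Draw $P_3$ backwards from the second terminal in the same way. The proposal is declared unacceptable if the segments do not fit together. On the event that they fit, the law of $P_1P_2$ is dominated by that of the free walk from the first terminal, and likewise for $P_2P_3$ and the second terminal. So $\lambda$ is a load bound.

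In this round we let a link ignore saturation of the sets of its own two terminals. This does not affect the proof of Lemma \ref{round}. By Lemmas \ref{spread} and \ref{hit}, each of $P_1P_2$ and $P_2P_3$ is acceptable with probability $1-o(1)$, and then has $O(L)$ windows in any ball of radius $3L$. Here the chance of a used window is $O(L\beta+Mk^{-10})$.

By Lemma \ref{mix}, the pair $(P_1,P_3)$ is within total variation distance $o(1)$ of an independent pair. By Lemma \ref{spread}(a), the windows of $P_1$ meet a fixed thin family of at most $M$ sets with probability $O(LH/q+M^2m^{-L/3})$. So the whole proposal is acceptable with probability $1-o(1)$, and Lemma \ref{round} applies. A $1$-cell receives at most $17L^2q+H+O(Hq\log L)\le L^3q$ sets, and (R2) gives the bound for $L$-cells.
\end{proof}

\section{The Absorber}

\subsection{The Reserved Types}
We choose a rich type $\omega$ near the boundary of the rich region, and two moves $v_2,v_3$.
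\begin{itemize}
\item If $k\le m$, let $\omega$ have $k_1=\lceil2\varepsilon k\rceil$ and $|k_2-k_3|\le1$, and put $v_c=e_1-e_c$.
\item If $k>m$, let $\omega$ have $m_1=\lceil2\varepsilon m\rceil$ and $|m_2-m_3|\le1$, and put $v_c=e_c-e_1$.
\end{itemize}
In both cases the other five ratios in the definition of $\rho(\omega)$ are at least $1/7$. A type is \textbf{reserved} if it is not rich or is within distance $3$ of $\omega$. Let $\cR$ be the family of all sets of reserved types.

Call a type \textbf{deep} if $k_c\ge\varepsilon k+\ell+1$ and $m_c\ge\varepsilon m+\ell+1$ for all $c$. The \textbf{corridor} consists of $\omega-v_3$ and the types $\omega+iv_2$ with $0\le i\le\ell+4$. A type is \textbf{safe} if it lies in the corridor, or if it is deep and at distance more than $\ell+3$ from $\omega$. Every type with $\rho\ge3\varepsilon$ is safe. Finally, let $\tau^*$ be a largest type among those whose counts $k_c$ differ by at most one.

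\begin{lem}\label{exit}
\begin{enumerate}
\item[(a)] Every safe type is joined to $\tau^*$ by a path of $O(k)$ safe types. If $\rho(\tau)\ge3\varepsilon$, the path from $\tau$ can be chosen so that sizes never decrease and $\rho\ge\min\{\rho(\tau),1/4\}$ throughout.
\item[(b)] Every reserved type has an \textbf{exit}, which is a path of $r$ moves, with $L^3\le r\le k/20$, to a type with $\rho\ge4\varepsilon$. Each move, from source $a$ to target $b$, has $k_a\ge k/4$ and $m_b\ge m/4$, and multiplies the size by $\Omega(1/\varepsilon)$. None of the first $\ell$ moves arrives at a safe type.
\end{enumerate}
\end{lem}
\begin{proof}
A \emph{balancing move} has a source $a$ with $k_a$ largest and a target $b$ with $k_b$ smallest, where $k_a\ge k_b+2$. Then $m_b\ge m_a+1$, so both factors in \eqref{ratio} are at least $1$, and $\rho$ does not decrease. Balancing moves lead to $\tau^*$ or to a neighbor that is no larger. This proves the second claim of (a). For the first, any two deep types are joined by a shortest path of deep types. If it comes within distance $\ell+3$ of $\omega$, reroute it around the hexagon at distance $\ell+4$. The corridor also leads to this hexagon.

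For (b), suppose first that the type is not rich, and make balancing moves until $\rho\ge4\varepsilon$. While $\rho<4\varepsilon$, one factor in \eqref{ratio} is $\Omega(1/\varepsilon)$. Every two moves raise the least $k_c$ and lower the greatest. So all $k_c$ reach $4\varepsilon k$ within $O(\varepsilon k)$ moves, and all $m_c$ reach $4\varepsilon m$ within $O(\varepsilon m)$ moves. If $m>4k$, the latter condition always holds. Thus $r=O(\varepsilon k)$. No deep type can be reached in $\ell$ moves.

Next consider a type $\omega+iv_2+jv_3$ within distance $3$ of $\omega$. If $i\ge0$ and $j<0$, repeat the move $v_2$; otherwise repeat $v_3$. Stop when $\rho\ge4\varepsilon$. No move arrives in the corridor, and the other requirements follow from \eqref{ratio} and the choice of $\omega$. In both cases $\rho$ rises by at least $\varepsilon$, so $r\ge\varepsilon\min\{k,m\}\ge L^3$.
\end{proof}

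The proof shows that $\tau^*$ is a largest type. By (b), $|\cR|\le T^{-2}|\K_{\tau^*}|$. Also $|\cR|\ge|\K_\omega|\ge m^{0.9L}\ge n^{10}$.

\subsection{Construction}
A \textbf{port from $u$ to $w$} is a $(k-1)$-set $S$ together with two symbols $u,w\notin S$. A \textbf{device} has two states, off and on, and several ports. Each port will be served by a separate trail, called a wire, that covers $S+w$ when the device is off and $S+u$ when it is on. There are three kinds of devices.

\textbf{Point devices.} Take a walk $z_{2-k}\cdots z_{2k-1}$ avoiding a symbol $x$. Put $X=\{z_1,\dots,z_k\}$ and $p=\lfloor k/2\rfloor$. The two states are the strings
\begin{align*}
\text{off:}&\quad z_{2-k}\cdots z_p\,x\,z_{p+1}\cdots z_{2k-1},\\
\text{on:}&\quad z_{2-k}\cdots z_0\,x\,z_1\cdots z_k\,x\,z_{k+1}\cdots z_{2k-1}.
\end{align*}
Let $S_i=\{z_{i+1},\dots,z_{i+k-1}\}$. The on string covers $X$ and the sets $S_i+x$ for $1-k\le i\le k$. The off string does not cover $X$. It covers $S_{j-k}+z_j$ in place of $S_{j-k}+x$ for $1\le j\le p$, and $S_j+z_j$ in place of $S_j+x$ for $p<j\le k$. These replacements define $k$ ports, one from each symbol of $X$ to $x$.

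\textbf{Exchanges.} Take a walk of length $2k-2$ avoiding $u$ and $w$. Insert $u$ at its midpoint for the off state, and $w$ for the on state. Each of the $k$ substrings of length $k-1$ of the walk gives a port from $u$ to $w$.

\textbf{Triangles.} Take a string $S$ of $k-1$ distinct symbols avoiding $u$, $w$, and $0$. This device has no trail of its own. It has three ports on $S$: from $u$ to $w$, from $w$ to $0$, and from $0$ to $u$.

Switching a device on leaves the ends of its string unchanged. It also leaves unchanged the family covered by that string and by the wires at its ports, except that a point device gains $X$.

Each port has a \textbf{stub}, which will be the beginning or the end of its wire. Write the two symbols of the port as $x<y$, and let $s$ be the middle symbol of the substring $S$. A port from $y$ to $x$ is an \textbf{input}, and its stub is $S\,xy$, with $s$ moved to the front of $S$. A port from $x$ to $y$ is an \textbf{output}, and its stub is $xy\,S$, with $s$ moved to the back of $S$. In either case the stub covers $S-s+x+y$ and the set that the wire must cover in the off state.

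\subsection{Example}
Let $k=3$ and $X=\{1,2,3\}$. The two states of a point device are $ab1x23cd$ and $abx123xcd$. Both cover $b1x$, $12x$, and $23x$. Switching on gains $123$, and replaces $ab1$, $23c$, $3cd$ by $abx$, $x3c$, $xcd$. In general, about $k/2$ windows on each side of $X$ are common to both states. This leaves room to follow an exit before reaching any port.

\subsection{The Absorber Theorem}
\begin{absthm}
There is an Eulerian system $\cA$ with the following properties.
\begin{enumerate}
\item For each safe type $\sigma$, it has a vertex, called the \textbf{socket} of $\sigma$, whose symbols are contained in a set of type $\sigma$.
\item It covers a fraction $O(\varepsilon)$ of each $1$-cell of a rich type, and a fraction $O(k^{-20})$ of each $L$-cell of a safe type.
\item Let $\cU\subseteq\cR$ consist of sets not covered by $\cA$, and suppose that the number of its members containing any given symbol is divisible by $k$. Then some Eulerian system covers exactly $\cU$ and the sets covered by $\cA$, and has all the sockets as vertices.
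\end{enumerate}
\end{absthm}
\begin{proof}
\emph{The proposals.} Let $N=\lceil1000k|\cR|/n^2\rceil$. In one round, starting with no used sets, we place
\begin{itemize}
\item a point device for every $X\in\cR$;
\item $\lceil2N/k\rceil$ exchanges for every ordered pair $(u,w)$ of distinct symbols;
\item $k$ triangles for every pair $0<u<w$;
\item $7N$ \textbf{junctions} for every pair $x<y$, which are strings of $k-1$ distinct symbols with $xy$ in the middle;
\item a socket for every safe type.
\end{itemize}
The proposal for a device lists the windows of its off string and of its stubs. A junction or socket is proposed as the beginning of a string of length $k$, whose set we release again after the round. Everything except the point devices is uniformly random subject to its prescribed symbols and to fixed colors for the other symbols. For exchanges, triangles, and junctions, we choose the colors so that all types are within distance $O(1)$ of $\tau^*$.

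For $X\in\cR$, consider the exit of its type, of length $r$. Order $X$ uniformly subject to a color pattern, fixed for the type, in which $z_i$ and $z_{k+1-i}$ have the source color of the $i$th move. This is possible because $X$ has at least $k/4-r\ge2r$ symbols of each source color. Let $x$ be a uniformly random hole of the first target color. Extend the walk $(z_i)$ in both directions, avoiding $x$. Prescribe the colors so that $S_i+x$ and $S_{1-i}+x$ have the type reached by the first $\min\{i,r\}$ moves. For $2\le i\le r$, choose each new symbol uniformly among those that make this set unused. After that, take free steps.

\emph{The load.} We will obtain $\lambda=O(\varepsilon)$ everywhere, so the quotas keep the number of used sets in any $1$-cell at $O(\varepsilon m)$. Each restricted step above has $\Omega(m)$ choices, so it at most doubles probabilities compared with a free step. With free steps, the proposals summed over all $X$ of one type are invariant under permutations of $[n]$ that preserve colors. Their load is therefore constant on each type.

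A type is reached after $i$ moves from at most $7^i$ reserved types. By Lemma \ref{exit}(b), the windows $i\le r$ steps from their sets $X$ thus have total load at most $(O(\varepsilon))^i$. The sum over $i$ is $O(\varepsilon)$. On a safe type only $i>\ell$ occurs, and the sum is at most $L^{-\ell}\le k^{-20}$. The remaining sets of a point device have types within distance $O(1)$ of the end of the exit. Their total load is at most $k^{O(1)}(O(\varepsilon))^{L^3}\le1/T$.

There are $O(k|\cR|)$ exchanges and junctions, and by the same symmetry their load is at most $1/T$. There are $O(n^3)$ triangles and sockets. Each of their sets takes any given value with probability $O(n^3m^{-0.9L})$, so their load is also at most $1/T$. Hence in regular states all rich types are light and all safe types are clean.

\emph{Acceptability.} Apply Lemma \ref{spread}(b) to the walk $(z_i)$ of a point device. With probability $1-o(1)$ the proposal is thin, and sets belonging to positions more than $60L$ apart are different. Sets belonging to nearer positions are different too. Indeed, nearby sets $S_i$ are distinct, the sets avoiding $x$ are different windows of the walk, and the set $S-s+x+y$ of a stub is the only nearby set that omits $s$.

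The sets $X-z_1$ and $X-z_k$ are saturated with probability $O(J/k)$. So Lemma \ref{spread}(c), applied to each half of the on string, shows that with probability $1-o(1)$ no listed set is blocked. The sets $S_0+x$ and $S_1+x$ are used with probability $O(\varepsilon)$, and the rest of the exit is unused by construction. By Lemma \ref{hit}, some later set is used with probability $O(L\beta+k^{-9})$.

The other proposals can be viewed as coming from the final part of a long free walk, so the same lemmas apply to them. By Lemma \ref{round}, the round succeeds with high probability.

Given distinct $u$ and $x$, at most a fraction $10km/n^2$ of any type contains $u$ and avoids $x$. For such a set $X$, the symbol $x$ is chosen with conditional probability at most $8/m$. By \eqref{chernoff}, with high probability the point devices have at most $N$ ports on each unordered pair of symbols. The triangles add at most $kn\le N$, so each pair has at most $7N$ ports in all.

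\emph{The links.} By a theorem of Bollob\'as \cite{Bo}, on every sufficiently large vertex set there is an $8$-regular graph in which at least $|A|$ edges leave each set $A$ containing at most half of the vertices. For each pair $x<y$, put such a graph on its junctions, and assign the ports on this pair to distinct junctions. We want the following links marked with $xy$: one in each direction along every edge, one from each input stub to its junction, and one to each output stub from its junction. These links, joined to their stubs where they have one, are the \textbf{wires}.

We also want unmarked links. One leads from the last end of each wire or device trail back to its first end. Others form a directed cycle through all these ends and all the sockets. The resulting system $\cA$ will be Eulerian.

Every itinerary follows a path from Lemma \ref{exit}(a) to $\tau^*$, and then interchanges colors to reach one fixed pattern. Except for the sockets, we use the paths along which sizes do not decrease. All shadows then fall on safe types. Give every junction in advance the $O(1)$ terminals that it might need. Condition (S1) is then clear.

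For (S2), repeat the calculations above that gave the bounds $1/T$, counting both orders of a marked pair to preserve the symmetry. Each terminal contributes $O(M)$ windows. Except for the sockets, these lie in types at least $\varepsilon^{O(1)}$ times as large as the type at which the terminal starts. For triangles and sockets, the bound $O(n^3m^{-0.9L})$ applies to each window. So the expected shadow is at most $k^{O(1)}/T$. The Linking Theorem now supplies all the links, and properties 1 and 2 follow.

\emph{Absorbing.} Given $\cU$, switch on the point devices of its members. Let $f(u,w)$ be the number of ports from $u$ to $w$ on devices that are on, minus the number from $w$ to $u$. The device of $X$ has one port out of each symbol of $X$ and $k$ ports into $x$. The hypothesis on $\cU$ therefore gives
\[
\sum_w f(u,w)\equiv0\pmod k\qquad\text{for every }u.
\]
Triangles do not change these sums. For each pair $0<u<w$, switch on fewer than $k$ triangles so that $k$ divides $f(u,w)$. The congruence then shows that $k$ divides every $f(u,0)$ as well. Since $|f|\le2N$, we can switch on exchanges until $f=0$.

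Now for each pair $x<y$, equally many inputs and outputs are on. For a set $A$ of junctions, the number of these inputs in $A$ minus the number of these outputs in $A$ is at most $\min\{|A|,7N-|A|\}$. This is at most the number of wires from $A$ to the other junctions. By the integral max-flow min-cut theorem, there are directed paths of wires, no two sharing a wire, that join these inputs bijectively to these outputs.

In every wire on these paths, replace each $xy$ by $yx$. Between consecutive pairs lies a string $Q$ of length $k-1$, and the wire covers both $Q+x$ and $Q+y$ before and after the change. So only the windows at the ports change, and they change exactly as the devices require.

At each junction equally many incoming and outgoing wires were changed, so indegrees still equal outdegrees. The cycle of unmarked links still passes through all the old vertices, and each new vertex is reached from an input along changed wires. This proves property 3.
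\end{proof}

\section{Clearing a Type}

We aim to prove the following.

\begin{clearthm}
Let $\sigma_0,\sigma_1,\dots,\sigma_r$ be a shortest path of rich types, with $4\le r\le20\ell$, whose first two moves are equal. Suppose that $\sigma_0$ is light at the start, that $\sigma_1,\dots,\sigma_r$ are light, and that $\sigma_r$, $\sigma_r+v_2$, and $\sigma_r-v_3$ are clean. Let $e$ be a string of $k-1$ distinct symbols contained in a set of type $\sigma_r$.

Then there is an Eulerian system with $e$ as a vertex that covers only unused sets of the types named, and covers every unused set of type $\sigma_0$. It is built in $O(\log L)$ rounds. Outside $\sigma_0$ these rounds are negligible, except that in $\sigma_1$ and $\sigma_2$ two of them may use a fraction $O(\varepsilon)$ of each $1$-cell.
\end{clearthm}

\subsection{Construction}
For $i\in\{0,1\}$, we define a \textbf{long walk} in $\sigma_i$. Let $\cF$ be the family of unused sets of type $\sigma_i$, and suppose that every $1$-cell of this type contains at least $2q$ of them. Fix a color pattern of length $k$ and type $\sigma_i$. We require it to begin with the source colors of the moves from $\sigma_i$ to $\sigma_r$, and to end with the same colors in reverse order.

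Start with a uniformly random member of $\cF$, ordered uniformly subject to this pattern. At each step, append a uniformly random symbol such that the string remains a walk and the new window lies in $\cF$. Stop when there are $T$ windows. The colors have period $k$, so the last $k$ symbols again have our pattern. Finally, add a \textbf{tail} at each end, by taking cautious steps with the target colors of the moves from $\sigma_i$ to $\sigma_r$.

If the first $k-1$ symbols of the next window lie in $D$ members of $\cF$, each possible step has probability $1/(D-1)$. The corresponding backward rule has the same probabilities. So the uniform distribution on suitably colored orderings of members of $\cF$ is preserved. Each of the $T$ windows is therefore uniform on $\cF$, and given any stretch of at least $k$ symbols, the walk grows independently in the two directions.

By Lemma \ref{spread}, in a regular state a long walk is acceptable with probability $1-o(1)$ conditioned on any one of its $T$ windows being any given unblocked member of $\cF$. By Lemma \ref{spread}(c), the last of these windows is unblocked with probability $1-o(1)$. So the walk is acceptable with probability $1-o(1)$ without the conditioning as well.

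Both ends are terminals. All terminals in this section get itineraries that begin with a pattern of type $\sigma_r$ and interchange colors until they reach one fixed pattern. Interchanges of color $1$ with colors $2$ and $3$ suffice, so only the three clean types are visited.

\begin{rem}
Suppose a round proposes $O(|\cF|/T)$ long walks. Summed over the trials, the law of the $k$ symbols from which a tail starts is at most $O(|\K_{\sigma_i}|/T)$ times the uniform law on strings with their colors. By \eqref{ratio}, the tails have load $T^{-1+o(1)}$, and the expected shadow of the terminals is also $T^{-1+o(1)}$. So these terminals are scattered.
\end{rem}

\subsection{Properties}
Call a family $\cU\subseteq\K_{\sigma_0}$ \textbf{sparse} if it has at most $\delta m^2$ members in each $2$-cell, and at most $\delta km$ members at distance $1$ from any given $k$-set.

\begin{lem}\label{thinning}
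With high probability, $O(\log L)$ rounds of long walks in $\sigma_0$ leave a sparse family of unused sets of type $\sigma_0$.
\end{lem}
\begin{proof}
Let $\cF_0$ be the unused family at the start of a round, and suppose that it has at least $100q$ members in every $1$-cell of $\sigma_0$. Make $\lfloor|\cF_0|/(100T)\rfloor$ trials. Throughout, $|\cF|\ge0.99|\cF_0|$, so we can take $\lambda=1/99$ on $\cF_0$ and $\lambda=0$ on the rest of the type. The quotas then leave at least half of $\cF_0$ in every $1$-cell, and Lemma \ref{round} applies.

Consider a $2$-cell with $s\ge\delta m^2$ members of $\cF_0$, or a neighborhood with $s\ge\delta km$ members. By (R1), at most $J(m+1)=o(s)$ of them are blocked. A trial covers each unused, unblocked member with probability at least $T/(2|\cF_0|)$. If at most $s/2000$ members are covered in the round, the conditional expectations therefore add up to at least $s/500$. By \eqref{chernoff}, this has probability at most $e^{-s/(2000H)}$. Since $mL=o(s/H)$, with high probability every such cell and neighborhood loses at least a fraction $1/2000$.

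After $\lceil2000\log(1/\delta)\rceil$ rounds the unused family is sparse. Every $1$-cell began with at least $\varepsilon m/2$ unused sets, and has been halved at most this many times. So it always has at least $L^{-O(1)}m$ of them, with an exponent independent of $C_1$. We choose $C_1$ so that this is at least $100q$.
\end{proof}

We now cover the sparse remainder by diverting long walks in $\sigma_1$.

\begin{lem}\label{divert}
Suppose the family $\cU$ of unused sets of type $\sigma_0$ is sparse. With high probability, one round reduces its density in every $L$-cell to at most $1/T$. This round has load $O(\varepsilon)$ on $\sigma_1$ and $\sigma_2$, has load $T^{-1+o(1)}$ on $\sigma_3,\dots,\sigma_r$, and has scattered terminals.
\end{lem}
\begin{proof}
\emph{The proposal.} Let $a$ and $b$ be the source and target of the first move. Let $h$ be least with $4^h\ge L^{14}$. An \textbf{option} is an $(h+1)$-subset of $\{1,\dots,2h\}$ whose sum lies in a fixed most popular residue class modulo $2h$. The number $B$ of options satisfies $L^{13}\le B\le4L^{14}$, and different options $I,I'$ have $|I\setminus I'|\ge2$.

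Make $\lfloor\varepsilon|\K_{\sigma_1}|/T\rfloor$ trials, each starting from a long walk in $\sigma_1$. Choose the pattern so that its middle half contains $\lfloor\varepsilon k/(10h)\rfloor$ disjoint \textbf{blocks} colored $a^hba^h$. We use the blocks in every second period, omitting the first two and last two periods. This gives at least $\varepsilon T/(50h)$ blocks in a walk.

To apply an option $I$ to a block, rearrange it so that the symbols of color $a$ indexed by $I$ come first, then the symbol of color $b$, and then the rest. Keep the original order within each group. This affects only the windows that end inside the block, which we call \emph{entering}, and those that begin inside it, which we call \emph{leaving}. One entering window now has type $\sigma_0$, and we call it the \textbf{catch} of $I$. One leaving window has type $\sigma_2$. All others keep type $\sigma_1$.

The \emph{entering stretch} is the block with the $k$ symbols before it, and the \emph{leaving stretch} is the block with the $k$ symbols after it. Call $I$ \emph{admissible} if neither stretch repeats a symbol and all the new windows are unused and unblocked. In particular, its catch lies in $\cU$. Apply the first admissible option, if there is one, in each block that we use.

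No substring of length $k$ or $k+1$ cuts two of these blocks. So the changes do not interact, and the result is a walk whose windows are unused. Each window has moved by distance $O(h)$. By Lemma \ref{spread}, the proposal is acceptable with probability $1-o(1)$.

Since $\sigma_1$ is light, the probability of any value of a stretch is at most $1+o(1)$ times its probability for a uniformly random walk with those colors. It is at least that uniform probability if all windows of the stretch are unused.

\emph{The load.} Take $\lambda=\infty$ on $\sigma_0$. The original windows have load $O(\varepsilon)$, and the tails were treated above. Fix a block, an option, and the position of a new window $Y$ other than the catch. We claim that the probability that the option is admissible and $Y$ has a given value is $O(\delta\varepsilon^{-2})$ divided by the size of the type of $Y$.

If $Y$ is entering, we may assume that the entering stretch is a uniformly random string of distinct symbols with its colors. Given $Y$, either the catch is uniform among at least $\varepsilon^2km$ neighbors of $Y$, or it contains at least two uniformly random holes of $Y$. By sparseness, it lies in $\cU$ with probability $O(\delta\varepsilon^{-2})$. If $Y$ is leaving, reveal the leaving stretch and then generate the walk backwards. The two earliest symbols of the catch are revealed last, each with at least $\varepsilon m/2$ equally likely values, and the same bound follows.

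There are $O(TB)$ choices of block, option, and position. So the new windows have load $O(\varepsilon B\delta\varepsilon^{-4})=o(\varepsilon)$, and Lemma \ref{round} applies.

\emph{The chance of being caught.} Let $X\in\cU$ be unused and unblocked, and fix a block and an option $I$. A uniformly random entering stretch has distinct symbols and gives $I$ the catch $X$ with probability $(1-o(1))/|\K_{\sigma_0}|$. Given this, its other $2h+1$ symbols are uniformly random distinct holes of $X$ with prescribed colors.

Every other window of the stretch, old or new, contains one of these holes. So one of those windows is used with probability $O(h\beta)$. A saturated set inside one of them must also contain one of these holes, and by (R1) this has probability $O(hJ/(\varepsilon m))$. The catch of any other option contains two of the holes, so one of those catches lies in $\cU$ with probability $O(B\delta\varepsilon^{-2})$. All three probabilities are $o(1)$, and the stretches avoiding these events are at least as likely for the long walk as they are uniformly.

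Fix such a stretch and grow the walk in both directions. The leaving stretch repeats a symbol with probability $O(h^2/(\varepsilon m))$. Each new leaving window ends in a symbol chosen uniformly from at least half of the holes of its color, so one of these windows is used with probability $O(h\beta)$. Together with Lemma \ref{spread}, this shows that with probability $1-o(1)$ the option $I$ is the only admissible one in its block and the proposal is acceptable.

An acceptable proposal contains $X$ at most once. Summing over blocks and options, a trial covers $X$ with probability at least $\varepsilon TB/(100h|\K_{\sigma_0}|)$. By \eqref{ratio}, this bound times the number of trials is $\Omega(\varepsilon^4B/h)$, which exceeds $L^4$.

Divide the trials into $L^2$ nearly equal batches. Suppose an $L$-cell of $\sigma_0$ has $s\ge m^2$ unused sets at the start of a batch. Until half are covered, at least $s/4$ are unused and unblocked. By \eqref{chernoff}, the batch covers half of them except with probability $e^{-s/(2H)}$. With high probability, every $L$-cell therefore ends with density at most $\max\{2^{-L^2},m^{2-0.9L}\}\le1/T$.
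\end{proof}

\subsection{The Clearing Theorem}
\begin{proof}[Proof of the Clearing Theorem]
Apply Lemmas \ref{thinning} and \ref{divert}, and let $\cU$ be what remains of type $\sigma_0$. Mark its members as used, and run one more round with a trial for each $X\in\cU$. Order $X$ uniformly subject to a fixed suitable color pattern. In each direction, take one cautious step into $\sigma_1$, then $L$ cautious steps within $\sigma_1$, and then cautious steps along the path to $\sigma_r$. The proposal lists the windows other than $X$.

An end of the ordering of $X$ is saturated with probability $O(J/(\varepsilon k))$. So by Lemma \ref{spread} the proposal is acceptable with probability $1-o(1)$.

Summed over $X$, the law of the ordering and its first $i$ steps is at most $O(|\K_{\sigma_0}|)$ times the uniform law on walks with these colors, restricted to walks that start in $\cU$. Generate such a walk backwards from a given last window. By sparseness and Lemma \ref{hit}, it starts in $\cU$ with probability $O(\delta\varepsilon^{-2})$. If $i\ge L$, this probability is at most $2/T$, even given the order of the last window. Hence the load is $O(L\delta\varepsilon^{-4})=o(\varepsilon)$ on $\sigma_1$ and $T^{-1+o(1)}$ on the later types. The same estimate shows that the terminals are scattered, and Lemma \ref{round} applies.

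Every set of type $\sigma_0$ is now covered. Arrange the new trails and the string $e$ in a cyclic order, treating $e$ as one forward and one backward terminal. The Linking Theorem joins each to the next, giving the required Eulerian system.
\end{proof}

\section{Proof of the Main Theorem}

We have seen that the divisibility condition is necessary, so assume that it holds. Taking $C=10C_1+1$ ensures that $m\ge L^{10C_1}$ for large $k$.

\subsection{Preliminaries}
\begin{lem}\label{route}
Let $\tau$ be a type that is not reserved, and put $d=d(\tau,\omega)$. There is a shortest path from $\tau$ to $\omega$, all of whose types are rich, with an initial part $\tau=\sigma_0,\dots,\sigma_r$ such that $4\le r\le20\ell$, the first two moves are equal, and the types $\sigma_r$, $\sigma_r+v_2$, $\sigma_r-v_3$ are safe. These three types are within distance $d-3$ of $\omega$.
\end{lem}
\begin{proof}
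All types on a shortest path from $\tau$ to $\omega$ are rich, since the counts change monotonically. Such a path uses at most two different moves, which can be made in any order. As $d\ge4$, we can begin with two equal moves.

If $d\le20\ell$, take $r=d$. The three types then lie in the corridor. Otherwise take $r=10\ell$. Whenever one of the six counts exceeds its threshold $\varepsilon k$ or $\varepsilon m$ by less than $\ell+2$, it is below its value at $\omega$, so one of the remaining moves increases it. Give priority to such moves. After at most $6(\ell+2)$ of them, all margins are at least $\ell+2$, and they stay so. Hence $\sigma_r$ and its neighbors are deep, and they are at distance at least $10\ell$ from $\omega$. The last claim holds because $r\ge4$.
\end{proof}

\subsection{Constructing the Component Systems}
First build the absorber $\cA$. Then go through the types that are not reserved, in order of decreasing distance from $\omega$. For each type $\tau$, apply the Clearing Theorem to the path of Lemma \ref{route}, with $e$ the socket of $\sigma_r$, and fix a successful outcome. Apart from $\tau$ itself, this uses only types closer to $\omega$, and none of those has been cleared.

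We must check that the required types are light or clean. Clearing $\tau$ affects only types within distance $20\ell+1$ of $\tau$. So before its own turn, a rich type $\sigma$ is affected by the absorber and by $O(\ell^2\log L)\le L^3$ further rounds. All these rounds are negligible in $\sigma$, except for $O(1)$ that belong to types within distance $2$ of $\sigma$. The used fraction of each $1$-cell of $\sigma$ is therefore at most
\[
O(\varepsilon)+\frac{L^6q}{\varepsilon m}\le\beta,
\]
and $\sigma$ is light.

Next, let $\sigma$ be one of the three types that must be clean while $\tau$ is cleared. It is at least $3$ closer to $\omega$ than $\tau$ and every earlier type. So all clearing rounds so far, including the current ones, are negligible in $\sigma$. Since $\sigma$ is safe, the used fraction of each of its $L$-cells is at most
\[
O(k^{-20})+L^3T^{-1/5}\le k^{-10}.
\]
Both estimates use only the allowances of the rounds, so they hold in every regular state.

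\subsection{Putting the Pieces Together}
Each system given by the Clearing Theorem shares a socket with $\cA$. Their union with $\cA$ is thus an Eulerian system, and it covers every set outside $\cR$. Let $\cU\subseteq\cR$ be the family that it misses. Every symbol lies in $\binom{n-1}{k-1}$ members of $\K$. By Lemma \ref{euler} and the divisibility condition, the number of members of $\cU$ containing it is a multiple of $k$.

Replace $\cA$ by the system given by property 3 of the Absorber Theorem. The sockets are still vertices, so the union remains Eulerian, and it now covers every member of $\K$ exactly once. Lemma \ref{euler} turns it into a universal cycle. \qed

\begin{proof}[Proof of the Corollary]
For large $k$ we have $k<n_0(k)\le k+\lceil(\log k)^C\rceil$. For the second claim, use the Main Theorem when $k\ge k_0$, and Theorem \ref{gjko} for the finitely many smaller $k$. Finally, $k\binom nk=n\binom{n-1}{k-1}$, so the divisibility condition holds whenever $n$ and $k$ are coprime, and in particular when $n=2k+1$.
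\end{proof}

\section{Future Directions}

\subsection{The remaining range}
We have not settled whether $n\ge k+3$ always suffices. For large $k$, our theorem leaves the range $3\le n-k<(\log k)^C$. The method needs $m$ to grow with $k$: a $1$-cell has at most $m+1$ members, and we need nearly all of the $k$ cells through a typical window to stay below their quotas at once. The case of constant $m$ seems to call for a different idea.

\subsection{Small values of $k$}
The constants $C$ and $k_0$ given by the proof are very large, and we have not tried to optimize them. The theorem therefore gives no new information about $n_0(4)$ or $n_0(5)$. Explicit constructions such as those of \cite{Ja,Hu,Ru} remain better suited to those values.

\end{document}
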